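\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tile}{\mathsf{T}}
\newcommand{\step}[2]{\underline{\textsc{Step #1}}: #2.}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Arbitrary Dissipation Measures in Ideal Turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite Radon measure on space-time is the Duchon--Robert distribution of a weak solution to the incompressible Euler equations which belongs to $L^3_tB^\sigma_{3,\infty}$ for all $\sigma<\frac13$, in any dimension $d\geq 2$. The measure may be atomic, carried by a surface or by a fractal, or multifractal. Hence, up to the Onsager exponent, the equations put no constraint on where and when energy is dissipated. This answers, for third order moments, a question of De Rosa, Drivas, Inversi and Isett. The proof couples a convex integration scheme made of piecewise constant fields with a transport network which delivers kinetic energy to the prescribed measure.
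\end{abstract}

\maketitle

\section{Introduction}
Let $d\geq 2$ and $\T^d=\R^d/\Z^d$. This paper deals with weak solutions to the Euler system
\begin{equation}\label{E}\tag{E}
\left\{\begin{array}{l}
\partial_t u+\dv(u\otimes u)+\nabla q=0\\
\dv u=0
\end{array}\right.\qquad\text{in }\T^d\times(0,T).
\end{equation}
If $u\in L^3_{x,t}$, the zero-mean pressure belongs to $L^{3/2}_{x,t}$, and the Duchon--Robert distribution \cite{DR00} of $u$ is
\begin{equation}\label{DR}
D:=-\partial_t\frac{|u|^2}{2}-\dv\left(\left(\frac{|u|^2}{2}+q\right)u\right).
\end{equation}
It describes the anomalous dissipation in Onsager's theory of ideal turbulence \cite{O49}, and it vanishes if $u\in L^3_tB^\sigma_{3,\infty}$ for some $\sigma>\frac13$ \cite{CET94,DR00}. Experiments suggest that the dissipation of a turbulent flow is a singular, multifractal measure \cite{MS91}.

De Rosa, Drivas, Inversi and Isett \cite{DDII} showed that the regularity of $u$ restricts $D$. If $u\in L^p_tB^\sigma_{p,\infty}$ with $p\geq3$ and $\sigma\in(0,1)$, then $D\in B^{\frac{2\sigma}{1-\sigma}-1}_{p/3,\infty}$ locally. If moreover $D$ is a non-trivial measure concentrated on a set of Hausdorff dimension $\gamma$, then
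\begin{equation}\label{rigid}
\frac{2\sigma}{1-\sigma}\leq 1-\frac{p-3}{p}(d+1-\gamma).
\end{equation}
In \cite[Section 5.3]{DDII} they raise two problems in the opposite direction. The first is to construct solutions whose dissipation is a non-trivial lower-dimensional measure. The second, and stronger, is to prescribe $D$ freely within a suitable class, keeping the corresponding Besov regularity of $u$. We solve both for $p=3$, where the class can be taken to be that of all finite measures. We write $\delta_hu(x,t):=u(x+h,t)-u(x,t)$.

\begin{theorem}[Prescribed dissipation]\label{T:main}
Let $\mu$ be a finite real-valued Radon measure on $\T^d\times(0,T)$. There exists a weak solution $u\in L^\infty_tL^2_x\cap L^3_{x,t}$ to \eqref{E} such that $D=\mu$ and
\begin{equation}\label{S3}
\int_0^T\!\!\int_{\T^d}|\delta_hu|^3\,dx\,dt\lesssim |h|\exp\left(\big|\log|h|\big|^{\frac45}\right)\qquad\text{for }0<|h|\leq\tfrac12.
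\end{equation}
In particular $u\in L^3_tB^\sigma_{3,\infty}$ for all $\sigma<\frac13$. Given any $E_0\geq0$, the solution can be chosen so that also
\begin{itemize}
\item[(i)] $u\in L^p_tB^\sigma_{p,\infty}$ whenever $p\geq3$ and $0<\sigma p<1-\frac d2(p-3)$;
\item[(ii)] $\frac12\int_{\T^d}|u(x,t)|^2\,dx=E_0+\mu^+\big(\T^d\times(t,T)\big)+\mu^-\big(\T^d\times(0,t)\big)$ for a.e.\ $t$.
\end{itemize}
\end{theorem}

Here $\mu^\pm$ are the positive and negative parts of $\mu$. Nothing is assumed on the size, the dimension or the regularity of $\mu$, and there is no external force. If $\mu\geq0$, the solution satisfies the local energy inequality. The closest earlier result is the theorem of Giri, Kwon and Novack \cite{GKN}, which gives, for $d=3$ and each fixed $\sigma<\frac13$, solutions in $C^0_tB^\sigma_{3,\infty}$ with $D\geq0$ and $D\neq0$. It does not provide singular dissipation. A fuller comparison is made in Section \ref{S:comparison}.

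\begin{corollary}[Lower-dimensional dissipation]\label{C:dim}
Among the weak solutions to \eqref{E} which satisfy \eqref{S3} and have $D\geq0$, every non-empty compact subset of $\T^d\times(0,T)$ occurs as the support of $D$. For every $\gamma\in[0,d+1]$ there is such a solution for which $D$ is the restriction of $\mathcal H^\gamma$ to a compact set of finite and positive $\mathcal H^\gamma$ measure.
\end{corollary}

The threshold in (i) is optimal for a statement which covers all measures. Moreover, measures cannot be replaced by the negative Besov spaces of \cite{DDII}.

\begin{proposition}[Sharpness]\label{P:sharp}
The following hold.
\begin{itemize}
\item[(i)] If $p\in[3,\infty)$, $\sigma\in(0,1)$ and $\sigma p>1-\frac d2(p-3)$, a Dirac mass is not the Duchon--Robert distribution of any weak solution in $L^p_tB^\sigma_{p,\infty}$.
\item[(ii)] There is a distribution which belongs locally to $B^{-\varepsilon}_{1,\infty}$ for all $\varepsilon>0$ and is not the Duchon--Robert distribution of any weak solution in $L^3_{x,t}$.
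\end{itemize}
\end{proposition}

Let us describe the proof of Theorem \ref{T:main}. At each stage space-time is partitioned into cells. A cell of size $r$ and speed $a$ lasts for a time $r/a$ and is assigned the energy $E=a^2r^d$. A velocity fluctuation of amplitude $a$ and scale $r$ in this cell contributes about $E\min\{r,|h|\}$ to the left hand side of \eqref{S3}. We therefore need the sum of the energies of all cells to grow more slowly than any negative power of their size.

Two operations are alternated. \emph{Stirring} (Proposition \ref{P:stir}) replaces a constant Reynolds stress by fine shear layers, which solve \eqref{E} exactly. Errors survive only near a set of essentially codimension one. \emph{Delivery} (Proposition \ref{P:deliver}) moves energy towards $\mu$. The energy not yet delivered is recorded in a transport plan. Most of each journey in the plan is realized by thin tubes filled with isotropic Reynolds stress, and the two ends are left to smaller cells.

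The main difficulty is that $\mu$ may charge every region which has already been set in motion, while the speed it requires may go up and down infinitely often as the scale decreases. We handle this with a dichotomy. If the plan in a cell has very little mass, the tubes are routed along a network of codimension one, and the rest of the cell is cut into slow cells which follow the fluid. Otherwise the whole cell is refined wastefully. The waste is then bounded in terms of the mass of the plan, and so it does not compound along the iteration.

Section \ref{s:tools} introduces the relaxed system and the geometric objects. Theorem \ref{T:main} is proved in Section \ref{s:proofs}, and its consequences are collected in Section \ref{s:cor}. Section \ref{s:disc} contains the proof of Proposition \ref{P:sharp}, the relation to earlier work and the limitations of the result.

\section{Tools}\label{s:tools}
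We work on $\R^{d+1}$, with points $z=(x,t)$. Distances, diameters, neighbourhoods and speeds of curves refer to the maximum norm $|\cdot|_\infty$, while $|\cdot|$ is the Euclidean or the operator norm. The letter $C$ denotes constants which depend only on $d$. A number is dyadic if it is an integer power of $2$. A partition is a covering by closed sets with disjoint interiors. Throughout, $k\geq k_0$ is an integer, where $k_0=k_0(d)$ is sufficiently large, and
$$\rho=\rho_k:=2^{-k^3}.$$

\subsection{Coverings and tiles}
Let $N_s(A)$ be the least number of cubes of side $s$ which cover $A$. We often use the following comparison of volumes. If some sets with disjoint interiors lie in the $Cs$-neighbourhood of $A$, and each contains a cube of side $s/C$, then their number is at most a constant times $N_s(A)$.

For dyadic $s$, the hyperplanes
$$2t+x_i\in s\Z,\qquad 2t-x_i\in s\Z\qquad(i=1,\dots,d)$$
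partition $\R^{d+1}$ into convex polytopes, called \emph{tiles} of size $s$. These partitions are nested. A tile of size $s$ has diameter at most $s$. By periodicity there are finitely many shapes, so it contains a cube of side $s/C$. A bounded open set $\Omega$ is partitioned by the maximal tiles contained in it, and those of size $s$ lie within distance $2s$ of $\partial\Omega$.

\subsection{The relaxed system}
A \emph{state} is a quadruple $Z=(v,S,e,f)$, where $v,f\in\R^d$, $e\in\R$ and $S$ is a symmetric matrix. Its pressure, Reynolds stress and energy current are
\begin{equation}\label{derived}
q:=\frac{\tr S-2e}{d},\qquad R:=S-v\otimes v-qI,\qquad J:=f-(e+q)v-Rv.
\end{equation}
Note that $2e=|v|^2+\tr R$, so that $(v,q,R,J)$ determines $Z$. For $\delta\in[\frac1{20},\frac1{10}]$, a state is \emph{$\delta$-admissible}, with \emph{amplitude} $b\geq0$, if
$$\tr R=d\,b^2,\qquad |R-b^2I|\leq\delta b^2,\qquad |J|\leq\delta b^3.$$
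It is \emph{exact} if $R=0$ and $J=0$. Adding $(0,0,e_1,f_1)$ to a state has the effect
\begin{equation}\label{add}
R\mapsto R+\frac{2e_1}{d}I,\qquad J\mapsto J+f_1-e_1v.
\end{equation}

A \emph{step field} is a state-valued map on $\R^{d+1}$ which is locally constant outside finitely many hyperplanes and solves
\begin{equation}\label{lin}
\dv v=0,\qquad\partial_tv+\dv S=0
\end{equation}
in distributions. Its \emph{jump set} is the closed set of points near which it is not a.e.\ constant. Its dissipation is
$$D[Z]:=-\partial_te-\dv f.$$
Pointwise statements about step fields are meant almost everywhere.

A \emph{frame} of size $r>0$, speed $a>0$ and drift $U\in\R^d$ is a map
$$\Phi(x,t)=\left(x_0+rx+\tfrac ra\,tU,\ t_0+\tfrac ra\,t\right).$$
Frames form a group. A frame acts on a field by moving its value at $z$ to $\Phi(z)$ and changing $(v,q,R,J)$ into $(U+av,a^2q,a^2R,a^3J)$. This preserves \eqref{lin} and admissibility, and it transforms $D[Z]$ into $a^2r^d\,\Phi_\#D[Z]$. For $U=0$ this is scaling. For $r=a=1$ it follows from \eqref{lin} and the formulas
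$$\tilde S=S+v\otimes U+U\otimes v+U\otimes U,\qquad \tilde e=e+v\cdot U+\tfrac12|U|^2,\qquad \tilde f=f+SU+\tfrac12|U|^2v+\tilde eU.$$
Adding a constant $c$ to the pressure, that is passing to $(v,S+cI,e,f+cv)$, preserves \eqref{lin}, $R$, $J$ and $D[Z]$.

\subsection{Cutting off plane waves}
The next lemma allows us to truncate a plane wave without leaving the class of step fields.

\begin{lemma}\label{L:blocks}
Let $\nu$ be a unit vector and $|c|\leq1$. Let $W$ be a state-valued function on $\R$ which is constant on each interval $(j,j+1)$, has an integer period at most $2d-1$, has zero mean, and satisfies
\begin{equation}\label{cone}
v\cdot\nu=0,\qquad S\nu=cv,\qquad f\cdot\nu=ce.
\end{equation}
Then $W(x\cdot\nu-ct)$ is a sum of step fields with zero dissipation, called \emph{blocks}. Each block is bounded by $C\sup|W|$, its support has diameter at most $C$, and its jump set lies in at most $C$ hyperplanes. A unit cube meets at most $C$ of the supports.
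\end{lemma}

\begin{proof}
Let $\xi\perp\nu$ be a unit vector. For any function $G$, each of the following four fields solves \eqref{lin} and has zero dissipation. The components which are not listed vanish.
\begin{equation}\label{potentials}
\begin{aligned}
&v=\partial_\nu^2G\,\xi-\partial_\xi\partial_\nu G\,\nu,\qquad S=2\partial_t\partial_\xi G\,\nu\otimes\nu-\partial_t\partial_\nu G\,(\xi\otimes\nu+\nu\otimes\xi);\\
&S=\partial_\nu^2G\,\xi\otimes\xi-\partial_\xi\partial_\nu G\,(\xi\otimes\nu+\nu\otimes\xi)+\partial_\xi^2G\,\nu\otimes\nu;\\
&e=\partial_\nu^2G,\qquad f=-\partial_t\partial_\nu G\,\nu;\\
&f=\partial_\nu^2G\,\xi-\partial_\xi\partial_\nu G\,\nu.
\end{aligned}
\end{equation}
If $G=\Psi(x\cdot\nu-ct)$, each field is $\Psi''$ times a constant state. Let $\xi$ range over an orthonormal basis of $\nu^\perp$ and the normalized sums of two basis vectors. The corresponding states span the space \eqref{cone}, with uniformly bounded coefficients. It therefore suffices to decompose one of these fields when $\Psi''=g$ is a given periodic function with zero mean, constant on each $(j,j+1)$.

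We use a box spline \cite{BHR}. Let $G_0$ be the density of the image of the Lebesgue measure on $[0,1]^5$ under $y\mapsto\sum y_i\eta_i\in\R^3$, where the $\eta_i$ are
$$(1,0,0),\quad(0,1,0),\quad(0,0,1),\quad(1,2,1),\quad(2,1,1).$$
Any three of these vectors are independent. Hence, for $i\neq j$, the derivative $\partial_{\eta_i}\partial_{\eta_j}G_0$ is a linear combination of indicator functions of parallelepipeds. Since each $\eta_i$ is a combination of the others, the same is true of all second derivatives of $G_0$. Moreover
$$\sum_{l_1,l_2\in\Z}G_0(y_1-l_1,y_2-l_2,y_3)=\psi(y_3),\qquad\psi:=\mathbf 1_{[0,1]}*\mathbf 1_{[0,1]}*\mathbf 1_{[0,1]}.$$
The function $\psi''$ takes the values $1,-2,1$ on $(0,1),(1,2),(2,3)$. The second difference is invertible on periodic sequences with zero mean. Thus $g=\Psi''$ for $\Psi=\sum_jg_j\psi(\cdot-j)$, with $|g_j|\leq C\sup|g|$.

It follows that $\Psi(x\cdot\nu-ct)$ is the sum of the functions
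$$G=g_j\,G_0(t-l_1,\ x\cdot\xi-l_2,\ x\cdot\nu-ct-j)\,\chi,$$
where $\chi$ ranges over the indicator functions of the unit lattice cubes in the $d-2$ space variables orthogonal to $\xi$ and $\nu$. The derivatives in \eqref{potentials} do not act on $\chi$, so these functions give the required blocks.
\end{proof}

\subsection{Cells and plans}
A \emph{normalized cell} is a set
$$P=\{(x,t):\ 0\leq t\leq1,\ x_i^-(t)\leq x_i\leq x_i^+(t)\text{ for all }i\},$$
where the $x_i^\pm$ are affine with slopes in $[-1,1]$, and $1\leq x_i^+-x_i^-\leq3$ on $[0,1]$. We use the following notions.
\begin{itemize}
\item A \emph{link} is a pair $(z,z')$ of points of $P$, at least one of which is on $\partial P$, such that $|x'-x|_\infty\leq t'-t$. A \emph{plan} is a finite positive Borel measure $\pi$ on the set of links. Its mass is denoted by $m_P$, and $\partial\pi:=\int(\delta_{z'}-\delta_z)\,d\pi$.
\item An admissible step field is \emph{subordinate} to $P$ if $|v|\leq1$ and $b\leq1$ in $P$. Its \emph{complexity} $n_P$ is the least $n\geq1$ such that its jump set in the interior of $P$ lies in $n$ hyperplanes.
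\item Let $\Sigma\subset P$ be a closed set containing $\partial P$ and the jump set of $Z$ in $P$. The pair $(Z,\Sigma)$ is \emph{$H$-sparse} if
$$N_s(\Sigma)\leq Hs^{-d}\quad\text{for all }s\in[\rho,1]\qquad\text{and}\qquad\sum_iN_\rho(F_i)\leq H\rho^{-d},$$
where the \emph{faces} $F_i$ are non-empty compact subsets of hyperplanes which cover the jump set in the interior of $P$.
\end{itemize}
A \emph{cell} $P$ is the image of a normalized cell under a frame, which is part of the data. We denote its size, speed and drift by $r_P$, $a_P$ and $U_P$, and we define its \emph{energy} as
$$E_P:=a_P^2r_P^d.$$
The notions above are transferred to $P$ by the frame. In this transfer plans are multiplied by $E_P$, as dissipations are.

\section{Proof of the main result}\label{s:proofs}

\subsection{Stirring}
Suppose that $Z$ equals a constant admissible state, with velocity $v$ and amplitude $b>0$, on the image of a tile of size $1$ under a frame of size $s$, speed $b$ and drift $v$. We then call this image an \emph{adapted tile} of size $s$.

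\begin{lemma}[Lamination]\label{L:lam}
Let $Z$ be a step field which equals a constant $\delta$-admissible state with $v=0$ and $b=1$ on a tile $\tile$ of size $1$. Assume $\delta+k^{-5}\leq\frac1{10}$. There is a step field $Z'$, with $Z'=Z$ outside $\tile$ and $D[Z']=D[Z]$, which has the following properties in $\tile$.
\begin{itemize}
\item[(i)] It is $(\delta+k^{-5})$-admissible and $|v|\leq C$. Where it is not exact, $\frac12\leq b\leq C$.
\item[(ii)] Its jump set and $\partial\tile$ are covered by at most $2^{Ck^2}$ hyperplane sections of $\tile$.
\item[(iii)] Up to a null set, the region where it is not exact is partitioned into adapted tiles, the \emph{daughters} of $\tile$. Their sizes satisfy $s\leq C2^{-k}$ and $\sum s^{d+2/k}\leq k^8$. A daughter of size $s$ lies within distance $Cs$ of the sections in {\rm(ii)}.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that the pressure vanishes in $\tile$. Write $\tile=\{\theta\geq0\}$, where $\theta=\min_i\ell_i$ and the $4d$ affine functions $\ell_i$ satisfy $|\nabla_x\ell_i|=1$ and $|\partial_t\ell_i|=2$. Set
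$$\lambda:=2^{-k},\qquad\lambda_1:=k^{-6}\lambda,\qquad\lambda_2:=\lambda_1^k.$$

\step{1}{Splitting the state}

Let $\nu=\nu_1$ be a unit eigenvector of $R$. Choose an orthonormal basis $\nu_2,\dots,\nu_d$ of $\nu^\perp$ for which all the numbers $\nu_i\cdot R\nu_i$, $i\geq2$, are equal. This is done inductively, using that a trace-free quadratic form vanishes on some unit vector. Put $\xi_i:=R^{1/2}\nu_i$. Then $\xi_1$ is parallel to $\nu$, while $\xi_2,\dots,\xi_d$ are orthogonal to $\nu$ and have equal length. Moreover
$$R=\sum_i\xi_i\otimes\xi_i,\qquad J=\sum_ij_i\xi_i,\qquad\tfrac9{10}\leq|\xi_i|^2\leq\tfrac{11}{10},\qquad|j_i|\leq\tfrac18.$$
Let $\vartheta_1:=\frac1{2d-1}$ and $\vartheta_i:=\frac2{2d-1}$ for $i\geq2$. Define states $Z_i$ with zero velocity by
$$R_i=\frac{\xi_i\otimes\xi_i}{\vartheta_i},\qquad J_i=\frac{j_i\xi_i}{\vartheta_i},\qquad q_1=|\xi_1|^2\Big(1-\frac1{\vartheta_1}\Big),\qquad q_i=|\xi_1|^2\quad(i\geq2).$$
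Then $\sum\vartheta_iZ_i=Z$, and $S_i\nu=|\xi_1|^2\nu$ for all $i$. We also have $e_2=\dots=e_d$, and $f_i\cdot\nu=0$ for $i\geq2$. Hence $f_i\cdot\nu-ce_i$ does not depend on $i$ if
$$c:=\frac{f_1\cdot\nu}{e_1-e_2}=\frac{J\cdot\nu}{\frac12|\xi_1|^2-\frac14|\xi_2|^2}\in[-1,1].$$
Thus all the differences $Z_i-Z$ satisfy \eqref{cone}.

Next, fix $i$ and consider the numbers $y_l:=\sqrt{2/\vartheta_i}\,\cos(\phi+2\pi l/3)$, $l=0,1,2$. The averages of $y_l$, $y_l^2$ and $y_l^3$ are $0$, $1/\vartheta_i$ and $\frac14(2/\vartheta_i)^{3/2}\cos3\phi$. Since $|j_i|\leq\frac18$, we can choose $\phi$ so that the last average equals $2j_i/(\vartheta_i|\xi_i|^2)$. Then $Z_i$ is the average of the three exact states $Z_{il}$ with velocity $y_l\xi_i$ and pressure $q_i$. The differences $Z_{il}-Z_i$ satisfy \eqref{cone} with $c=0$ and with any unit normal orthogonal to $\xi_i$.

\step{2}{Two truncated laminates}

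Fix $C_1$ so that every affine function $\ell$ with $|\nabla_x\ell|=1$ and $|\partial_t\ell|\leq2$ oscillates by less than $C_1$ on the support of any block from Lemma \ref{L:blocks}. The hyperplanes $x\cdot\nu-ct\in\lambda_1\Z$ which meet $\tile$ are called \emph{walls}. There are at most $C/\lambda_1$ of them.

Consider the plane wave in the variable $x\cdot\nu-ct$ whose period consists of one layer of width $\lambda_1$ with value $Z_1-Z$ and, for each $i\geq2$, two such layers with value $Z_i-Z$. Decompose it by Lemma \ref{L:blocks}, rescaled by $\lambda_1$, and add to $Z$ the blocks supported in $\{\theta>2\lambda\}$. In $\{\theta>2\lambda+C_1\lambda_1\}$, the new field equals one of the $Z_i$ between any two consecutive walls.

In each of these convex regions take the plane wave with values $Z_{il}-Z_i$ and layers of width $\lambda_2$, and add those of its blocks which are supported in the region. The resulting field is bounded by $C$ in $\tile$ and equals $Z$ on $\{\theta<2\lambda\}$. With $w_1:=C_1(\lambda_1+\lambda_2)$ and $w_2:=C_1\lambda_2$, it is exact wherever
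\begin{equation}\label{exactset}
\theta>2\lambda+w_1\qquad\text{and}\qquad\dist(x\cdot\nu-ct,\lambda_1\Z)>w_2.
\end{equation}

\step{3}{Restoring admissibility}

In the remaining region we add a large amount of energy, borrowed from $\{0<\theta<\lambda\}$. Given $w>0$ and an affine function $\ell$ as in Step 2, put $\xi:=\nabla_x\ell$ and
$$\omega:=w\min\{\theta^+/\lambda,1\},\qquad g:=\Lambda\max\{-\omega,\min\{\ell,\omega\}\},$$
where $\Lambda$ is a large constant. The function $g$ is Lipschitz, piecewise affine and supported in $\tile$. Hence $(0,0,\partial_\xi g,-\partial_tg\,\xi)$ is a step field with zero dissipation. On the \emph{strip} $\{|\ell|<\omega\}$ it has $e=\Lambda$ and $|f|\leq2\Lambda$. Outside the strip it is bounded by $C\Lambda w/\lambda$, and there it vanishes if $\theta>\lambda$.

We obtain $Z'$ by adding these fields for all the pairs $(\ell,w)=(\ell_i-2\lambda,w_1)$ and, for each wall, for $(\ell,w)=(x\cdot\nu-ct-j\lambda_1,w_2)$. A point belongs to at most $4d+1$ strips. The fields of all the other strips contribute there at most
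$$C\Lambda\Big(\frac{w_1}{\lambda}+\frac{w_2}{\lambda_1\lambda}\Big)\leq C\Lambda k^{-6}.$$
At a point of some strip, \eqref{add} gives $\Lambda/d\leq b^2\leq C\Lambda$, $|R-b^2I|\leq C$ and $|J|\leq C\Lambda$. We fix $\Lambda=\Lambda(d)$ so large that such states are $\frac1{20}$-admissible. Almost every other point of $\tile$ either satisfies \eqref{exactset}, and then $Z'$ is exact, or has $\theta<2\lambda$, and then $|Z'-Z|\leq Ck^{-6}$. This proves (i). We used at most $C\lambda_2^{-d-1}$ blocks and strips, which gives (ii).

\step{4}{Counting the daughters}

Let $\Gamma$ consist of $\partial\tile$ and of the jump points of $Z'$ which lie in the closure of the non-exact region of $\tile$. We claim that
\begin{equation}\label{Gamma}
N_s(\Gamma\cap Q)\leq C(\lambda_1/s)^d\qquad\text{for all cubes $Q$ of side $\lambda_1$ and all }s\leq\lambda_1.
\end{equation}
The cube $Q$ meets at most $C$ blocks of scale $\lambda_1$ and at most $C$ strips. All the functions $\omega$ are multiples of a single one. So the jumps in $Q$ coming from these sources lie in at most $C$ hyperplanes. A block of scale $\lambda_2$ which meets the closure of the non-exact region lies within distance $C\lambda_2$ of a wall or of a hyperplane $\ell_i=2\lambda+w_1$. This gives \eqref{Gamma} for $s\geq\lambda_2$. It also shows that at most $C(\lambda_1/\lambda_2)^d$ such blocks meet $Q$, which gives \eqref{Gamma} for $s<\lambda_2$.

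Remove the jump set from the interior of $\tile$. In each component on which $Z'$ is not exact, take the maximal ones among the images of tiles under $(x,t)\mapsto(x+tv/b,t/b)$. These are the daughters. By (i) these maps are uniformly bi-Lipschitz, so a daughter of size $s$ lies within distance $Cs$ of $\Gamma$. By \eqref{Gamma}, there are at most $C\lambda_1^{-1}s^{-d}$ daughters of size $s\leq\lambda_1$.

Outside $\{\theta\leq3\lambda\}$, the non-exact region consists of separated strips of width $2w_2$. Hence all daughters have size at most $C\lambda$. For a suitable $C_2$, those of size $s>C_2\lambda_2$ lie in $\{0\leq\theta\leq C\lambda\}$, which is covered by $C\lambda\lambda_1^{-d-1}$ cubes of side $\lambda_1$. Their number is at most $C(\lambda/\lambda_1)s^{-d}$, by \eqref{Gamma} if $s\leq\lambda_1$ and by volume if $s>\lambda_1$. Finally, $s\leq C_2\lambda_2$ implies $\lambda_1^{-1}\leq Cs^{-1/k}$. In all cases there are at most $Ck^6s^{-d-1/k}$ daughters of size $s$. Summing over dyadic $s$ we get $\sum s^{d+2/k}\leq Ck^7\leq k^8$.
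\end{proof}

We now iterate the lemma down to the scale $\rho$. The resulting loss $H$ satisfies $\log H=o(\log\frac1\rho)$.

\begin{proposition}[Stirring]\label{P:stir}
Let $Z$ be a step field which equals a constant $\delta$-admissible state with $v=0$ and $b\in[\frac12,1]$ on $Q=[0,1]^{d+1}$. Assume $\delta+k^{-2}\leq\frac1{10}$. There are an integer $H\leq k^{Ck^2}$, a step field $Z'$ and a set $\Sigma\subset Q$ such that
\begin{itemize}
\item[(i)] $Z'=Z$ outside $Q$ and $D[Z']=D[Z]$;
\item[(ii)] in $Q$ the field $Z'$ is $(\delta+k^{-2})$-admissible, with $|v|\leq H$ and $b\leq H$;
\item[(iii)] $(Z',\Sigma)$ is $H$-sparse in $Q$, and $Z'$ is exact in $Q\setminus\Sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
Partition the interior of $Q$ into maximal adapted tiles as above. These form generation $0$. There are at most $Cs^{-d}$ of size $s$, so they also satisfy $\sum s^{d+2/k}\leq k^8$. We \emph{treat} each tile of generation $j$ and size larger than $\rho$, by applying Lemma \ref{L:lam} in its frame. The daughters form generation $j+1$. Sizes decrease by a factor $C2^{-k}$ at each generation. Hence finitely many tiles are treated, all of generation less than $2k^2$, and $\delta$ increases by at most $2k^{-3}$. Let $Z'$ be the final field.

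In generation $j$ we have $2^{-j-1}\leq b\leq C^j$ and $|v|\leq C^j$. This gives (ii). It also shows that the frame of a tile of size $s$ has Lipschitz constant at most $C^{k^2}s$. By Lemma \ref{L:lam}(iii),
$$\sum_{\rm treated}s^d\leq\rho^{-2/k}\sum_{j<2k^2}k^{8(j+1)}\leq k^{Ck^2}.$$
As faces we take the sections from Lemma \ref{L:lam}(ii) of all the treated tiles. For $s'\in[\rho,1]$, the faces $F$ of the tiles of size larger than $s'$ then satisfy
\begin{equation}\label{facesum}
\sum_FN_{s'}(F)\leq C^{k^2}\sum_{\rm treated}(s/s')^d\leq k^{Ck^2}(s')^{-d}.
\end{equation}
For $s'=\rho$ this is the required bound on the faces.

Let $\Sigma$ be the union of $\partial Q$, of all the faces, and of the closure of the union of the untreated tiles. Any tile of size at most $s'$ is contained in a first ancestor, possibly itself, of size at most $s'$. This ancestor lies within distance $C^{k^2}s'$ of $\partial Q$ or of the faces of its parent. Thus $\Sigma$ lies within distance $C^{k^2}s'$ of $\partial Q$ and of the faces in \eqref{facesum}. We conclude that $N_{s'}(\Sigma)\leq k^{Ck^2}(s')^{-d}$.
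\end{proof}

\subsection{Delivery}
The next operation refines a cell and realizes most of its plan. It does not change the velocity.

\begin{proposition}[Delivery]\label{P:deliver}
There is a dyadic constant $M_0=M_0(d)$ with the following property. Let $Z$ be a step field which is $\delta$-admissible in a normalized cell $P$ and subordinate to it. Let $(Z,\Sigma)$ be $H$-sparse, with $n$ faces, and let $\pi$ be a plan in $P$ of mass $m$. Assume one of
\begin{itemize}
\item[(L)] $m\leq\rho^{d+3}$ and $M:=M_0$;
\item[(H)] $m\leq1$, $\Sigma=P$ and $M:=\rho^{-d}$.
\end{itemize}
Then there are a step field $Z'$ and a finite partition of $P$ into cells $P'$, with plans $\pi_{P'}$, such that
\begin{itemize}
\item[(i)] $Z'=Z$ outside $P$, the two fields have the same velocity, and $D[Z']+\sum\partial\pi_{P'}=D[Z]+\partial\pi$;
\item[(ii)] $Z'$ is $\delta$-admissible in $P$ and subordinate to each $P'$;
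\item[(iii)] each $P'$ either has size $\rho$ or is \emph{wide}. The latter means that $P'\cap\Sigma=\emptyset$, that $r_{P'}\leq1$, and that, in its own frame, $P'$ is the unit cube and $Z'$ is constant on it with $v=0$ and $b\in[\frac12,1]$;
\item[(iv)] each $P'$ satisfies $m_{P'}\leq2m\leq E_{P'}$, $E_{P'}\geq\rho^{d+2}$ and $n_{P'}\leq n+C$;
\item[(v)] $\sum m_{P'}\leq Ck^3m$ and $\sum E_{P'}n_{P'}\leq Ck^6M^3H$.
\end{itemize}
\end{proposition}

\begin{proof}
Set $K:=2^8$, $\tau:=\rho/M$ and $\tau_1:=K_1\tau$. Here $K_1=K_1(d)\geq4$ is a dyadic constant, fixed in Step 3, and $M_0:=4K_1$. In both cases $\tau_1\leq\rho/4$. Let $d_\Sigma:=\dist(\cdot,\Sigma)$.

\step{1}{The partition}

Call a tile of size $s\in[\rho,1]$ good if it is contained in $P$ and $d_\Sigma\geq Ks$ on it. Let $\mathcal T$ be the family of maximal good tiles, and let $B$ be the complement in $\R^{d+1}$ of their interiors. Since $\partial P\subset\Sigma$, maximality gives the following.
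\begin{itemize}
\item[(a)] On a tile of $\mathcal T$ of size $s$ we have $Ks\leq d_\Sigma\leq3Ks$.
\item[(b)] Every point of $P$ with $d_\Sigma\geq2K\rho$ lies in a tile of $\mathcal T$.
\item[(c)] A point belongs to $B$ if $d_\Sigma<K\rho$. It also belongs to $B$ if, for some dyadic $s$, it lies on a hyperplane $2t\pm x_1\in s\Z$ and has $d_\Sigma<2Ks$.
\end{itemize}
For the last claim, note that a tile containing such a point in its interior has size at least $2s$. By (a), the family $\mathcal T$ has at most $CHs^{-d}$ tiles of size $s$, and therefore
\begin{equation}\label{tilesum}
\sum_{\tile\in\mathcal T}s_\tile^d\leq Ck^3H.
\end{equation}

On $\tile\in\mathcal T$ the field $Z$ is constant, with velocity $v_\tile$ and amplitude $b_\tile\leq1$. A \emph{sheared cube} is the image of a closed dyadic cube of $\R^{d+1}$ under $(x,t)\mapsto(x+tv_\tile,t)$. The \emph{core} of $\tile$ is the union of the sheared cubes of side $\rho$ whose $10\rho$-neighbourhood lies in $\tile$. Cores have distance at least $10\rho$ from $B$.

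Partition each core into maximal sheared cubes. Cut a cube of side $s$ into \emph{columns} of duration $s$ and width $r$, where $r$ is the least dyadic number with $r\geq\max\{\rho,b_\tile s\}$. A column is a cell of size $r$, speed $r/s$ and drift $v_\tile$, and $Z$ is subordinate to it. It is wide if $r>\rho$. Its energy is at least $\rho^{d+2}$, and the energies of the columns in one cube add up to at most $s^d$. A maximal cube of side $s$ lies within distance $Cs$ of $\partial\tile$, so there are at most $C(s_\tile/s)^d$ of them. By \eqref{tilesum},
\begin{equation}\label{columns}
\sum_{\rm columns}E_{P'}\leq Ck^6H.
\end{equation}

We partition the rest of $P$ separately in each slab $j\tau\leq t\leq(j+1)\tau$. A tile is defined by one convex condition on each pair $(x_i,t)$. Hence, in the slab, a core is either absent or a box which translates with velocity $v_\tile$ and whose sides are multiples of $\rho$. Enclose it in the smallest static box, made of cubes of the grid $\rho\Z^d$, which leaves a margin of at least $\rho$ throughout the slab. The margins are at most $3\rho$, so this box stays in $\tile$. Cut the shell between the two boxes along the lateral hyperplanes of the sheared cubes of side $\rho$ which form the core in the slab.

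Outside the static boxes, cut along those grid hyperplanes $x_i\in\rho\Z$ which stay at distance at least $\rho$ from $x_i^\pm(t)$ throughout the slab. All the resulting pieces have sides in $[\rho,3\rho]$. They are cells of size $\rho$, speed $M$ and drift $0$, and we call them \emph{short}. Each has energy $M^2\rho^d$ and volume at least $\rho^d\tau$. By (b), every point of a short cell lies within distance $C\rho$ of $\Sigma$ or of the boundary of a tile of $\mathcal T$. Their total volume is thus at most $Ck^3H\rho$, and
\begin{equation}\label{short}
\#\{\text{short cells}\}\leq Ck^3HM\rho^{-d}.
\end{equation}

\step{2}{Routes}

Let $(z,z')$ be a link of duration $L:=t'-t$. Links with $L=0$ can be discarded. We construct a curve $\gamma$ from $z$ to $z'$, parametrized by time and with speed at most $2$, and times $t\leq t_1\leq t_2\leq t'$, such that $\gamma$ lies in $B$ during $[t_1,t_2]$. The two remaining parts are called \emph{tails}. Each tail will be either trivial, or a segment in $P\setminus\Sigma$ which moves with the velocity of $Z$.

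If $L<128\rho$, take the straight segment, with $t_1=t$ and $t_2=t'$. One endpoint is in $\Sigma$, so the segment lies in $B$ by (c).

Let now $L\geq128\rho$. Put $\alpha:=2t+x_1$ and $\beta:=2t-x_1$, as functions on space-time. Both increase by at least $L$ from $z$ to $z'$. Let $s_*$ be dyadic with $L/64<s_*\leq L/32$, and let $s_0$ be the least dyadic number with $s_0\geq\max\{\rho,d_\Sigma(z)/K\}$. Since $d_\Sigma(z)\leq L$, we have $s_0\leq s_*$. Starting from $z$, move along a straight \emph{outer segment} until $\alpha\in s_0\Z$. Its velocity is chosen as follows, and its duration is at most $s_0$.
\begin{itemize}
\item If $d_\Sigma(z)\geq K\rho/2$, use the velocity $v(z)$ and let $t_1$ be the final time. Here $s_0\leq4d_\Sigma(z)/K$, so this tail stays within distance $d_\Sigma(z)/64$ of $z$, where $Z$ is constant.
\item Otherwise use the velocity $0$ and let $t_1=t$. Here $s_0=\rho$, and the segment lies in $B$ by (c).
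\end{itemize}
Next, keep $\alpha$ fixed and increase $\beta$ until $\beta\in s_0\Z$. Then, for $s=s_0,2s_0,\dots,s_*/2$, pass from $(\alpha,\beta)\in s\Z^2$ to $(\alpha,\beta)\in2s\Z^2$ by increasing first $\alpha$ and then $\beta$, each by $0$ or $s$. In total $\alpha$ and $\beta$ increase by at most $5s_*$.

Perform the same construction backward in time from $z'$. Since $10s_*<L$, the two points of $s_*\Z^2$ so obtained can be joined by increasing first $\alpha$ and then $\beta$. This determines $x_1$ as a function of time between the two outer segments, with speed $2$. The other coordinates are interpolated affinely there, and their speed is at most $(L+2s_*)/(L-2s_*)\leq2$.

During the stage at scale $s$, one of $\alpha,\beta$ is in $s\Z$, and both have increased by at most $6s$. So the curve is within distance $6s$ of $z$, and $d_\Sigma\leq Ks_0+6s<2Ks$. The same holds near $z'$. In the middle part one of $\alpha,\beta$ is in $s_*\Z$, and $d_\Sigma\leq2L<2Ks_*$. By (c), $\gamma$ lies in $B$ during $[t_1,t_2]$.

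The curve may leave $P$ laterally. For every link, let $\tilde\gamma$ be the nearest point projection of $\gamma|_{[t_1,t_2]}$, at each time, onto the box $\prod_i[x_i^-+2\rho,x_i^+-2\rho]$. Its speed is at most $2$. It still lies in $B$, since it is within distance $2\rho$ of $\partial P$ wherever it differs from $\gamma$. At the times $t_1$ and $t_2$ the curve $\gamma$ is in $P$, so there $|\tilde\gamma-\gamma|_\infty\leq2\rho$.

\step{3}{Tubes}

Call a link \emph{brief} if $L<4\tau_1$. All other links have $t_2-t_1\geq4\tau_1$. A \emph{node} is a half-open cube of the grid $\rho\Z^d$, placed at a time in $\tau_1\Z$. A link which is not brief \emph{visits} the nodes which contain $\tilde\gamma(j\tau_1)$, for $t_1+\tau_1\leq j\tau_1\leq t_2-\tau_1$. These nodes lie in $P$. A pair of consecutively visited nodes is an \emph{edge}, and its two cubes coincide or touch. The \emph{load} of a node or edge is the $\pi$-measure of the links which use it.

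Let $e_*:=M^2/(4\cdot9^d)$. In both cases (L) and (H) we have $m\leq e_*\rho^d$. So in each node of positive load we can choose a \emph{plate}, that is a box obtained by shortening the $x_1$ side of the cube, whose volume is the load divided by $e_*$. We slice the plate orthogonally to $x_1$ in two ways. The first slicing has one piece for each incoming edge, and a \emph{starting piece} for the links whose first node this is. The second has one piece for each outgoing edge, and an \emph{ending piece} for the links whose last node this is. Each piece has volume equal to the corresponding mass divided by $e_*$.

The two pieces which belong to an edge are translates of each other. Their convex hull is a \emph{tube}, with velocity $U$ satisfying $|U|\leq2\sqrt d\,\rho/\tau_1=2\sqrt d\,M/K_1$. We define $Z'$ by adding to $Z$, for each tube, the field $(0,0,e_*,e_*U)\mathbf 1_{\rm tube}$.

The tubes lie in $P$ by convexity. They lie within distance $2\rho$ of $B$, so they miss the cores. Almost every point belongs to at most $9^d$ of them. Since $1\leq M/K_1$, we can fix $K_1$ so large that
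$$e_*(|U|+1)\leq\tfrac1{20}(2e_*/d)^{3/2}.$$
By \eqref{add} and the superadditivity of $y\mapsto y^{3/2}$, adding a tube then preserves $\delta$-admissibility. The final amplitude satisfies $b^2\leq1+M^2/4\leq M^2$. This proves (ii) and (iii).

The dissipation of a tube is $e_*$ times the difference between the Lebesgue measures on its top and on its bottom. At each node, the incoming pieces minus the outgoing pieces equal the ending piece minus the starting piece. Therefore
\begin{equation}\label{network}
D[Z']-D[Z]=\int_{\text{not brief}}(\omega_{\rm end}-\omega_{\rm start})\,d\pi.
\end{equation}
Here $\omega_{\rm start}$ and $\omega_{\rm end}$ are the uniform probability measures on the starting piece of the first node and on the ending piece of the last node of the link.

A short cell meets at most $C$ tubes, and a face $F_i$ meets at most $CMN_\rho(F_i)$ short cells. Hence $n_{P'}\leq n+C$ and, by \eqref{short}, the complexities of the short cells add up to at most $Ck^3HM\rho^{-d}$. Columns have complexity $1$. Together with \eqref{columns}, this gives the second bound in (v).

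\step{4}{The new plans}

To a brief link we associate the segment from $z$ to $z'$. To any other link we associate the two broken lines
$$z\to\gamma(t_1)\to y\qquad\text{and}\qquad y'\to\gamma(t_2)\to z',$$
where $y$ and $y'$ are distributed according to $\omega_{\rm start}$ and $\omega_{\rm end}$. All these lines lie in $P$. By \eqref{network}, the integral of the Dirac masses at their final points, minus those at their initial points, is $\partial\pi-D[Z']+D[Z]$.

The segments $\gamma(t_1)\to y$ and $y'\to\gamma(t_2)$ have duration in $[\tau_1,2\tau_1]$ and diameter at most $4\rho$. Their speed is thus at most $4M/K_1\leq M$. They have an endpoint in $B$, so they miss the cores, and they meet at most $C$ short cells. The last two statements also hold for the segments of brief links.

We cut each line as follows. Let $\zeta_0$ be its initial point. Given $\zeta_i$, different from the final point, take the first cell, in a fixed order, which contains a non-trivial arc of the line starting at $\zeta_i$. Let $\zeta_{i+1}$ be the last point of the line in that cell. No cell is selected twice.

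We claim that $(\zeta_i,\zeta_{i+1})$ is a link of the selected cell. For a short cell the speed condition holds because the whole line has speed at most $M$. For a column it holds because both points are on the tail, which moves with the drift of the column. Each intermediate point $\zeta_i$ belongs to two cells, hence to the boundary of both. If the line is not cut at all, then either one of its endpoints is on $\partial P$, or the cell is short and one endpoint has time in $\tau\Z$. This proves the claim.

All choices are Borel. Integrating them with respect to $\pi$ defines plans $\pi_{P'}$ which satisfy (i) and $m_{P'}\leq2m$. The inequality $2m\leq E_{P'}$ follows from $E_{P'}\geq\rho^{d+2}$ in case (L), and from $E_{P'}=\rho^{-d}$ in case (H).

It remains to show that a tail meets at most $Ck^3$ cells. Non-trivial tails occur only in case (L), where $M=M_0$. Thus any part of a tail of duration $C\rho$ meets a bounded number of cells. If a tail is not covered by $\mathcal T$, then its duration is at most $C\rho$ by (b). Otherwise, by (a), it meets at most $C$ tiles of $\mathcal T$, all of size comparable to $s_0$.

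Fix one such tile $\tile$, and let $[t_-,t_+]$ be the time interval which the straight line containing the tail spends in $\tile$. Along this line all the functions $2t\pm x_i$ increase at rate at least $1$. Hence its distance from $\partial\tile$ at time $t$ is at least $\eta/3$, where $\eta:=\min\{t-t_-,t_+-t\}$. If $\eta\geq C\rho$, every cell containing that point is therefore a column of duration at least $\eta/C$. Such a column contains the line for its entire duration, and a point lies in at most $2^{d+1}$ columns. So at most $C$ cells are met for each dyadic range of $\eta$ between $\rho$ and $1$. This gives the first bound in (v).
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{T:main}]
Regard $\mu$ as a measure on $[0,1)^d\times(0,T)$, and set $\Omega:=[0,1]^d\times[0,T]$. We construct a solution on $\R^{d+1}$ which is supported in $\Omega$. The constants implicit in $\lesssim$ may depend on $\mu$, $T$, $E_0$ and $p$, but not on $k$ or $h$.

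\step{0}{Inductive statement}

Take the segments from $(x,0)$ to $(x,t)$ with weight $d\mu^+(x,t)$, those from $(x,t)$ to $(x,T)$ with weight $d\mu^-(x,t)$, and the segment from $(0,0)$ to $(0,T)$ with weight $E_0$. Let $\tilde\mu$ be the distribution of their final points minus that of their initial points. Then $\tilde\mu=\mu$ on $\{0<t<T\}$. Set
$$\delta^{(k)}:=\frac1{20}+\sum_{k_0\leq j<k}j^{-2}\leq\frac1{10},\qquad r_k:=\prod_{k_0\leq j<k}\rho_j\lesssim2^{-k^4/5}.$$
For each $k\geq k_0$ we construct a $\delta^{(k)}$-admissible step field $Z_k$ supported in $\Omega$, and a finite partition $\mathcal P_k$ of $\Omega$ into cells with plans. The field will be subordinate to each $P\in\mathcal P_k$, and
\begin{equation}\label{induction}
D[Z_k]+\sum_{P\in\mathcal P_k}\partial\pi_P=\tilde\mu,\qquad m_P\leq E_P,\qquad r_P\leq r_k,\qquad n_P\leq\rho_k^{-d-1}.
\end{equation}
To start, let $Z_{k_0}=0$ and cut $\Omega$ into $N$ equal time slabs. These are cells of size $1$ and speed $N/T$. The pieces of the segments above define their plans. Then \eqref{induction} holds if $(N/T)^2\geq|\mu|(\Omega)+E_0$.

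\step{1}{From $k$ to $k+1$}

We refine each $P\in\mathcal P_k$ separately, working in its frame. The resulting cells are denoted by $P''$.

Suppose first that $m_P>\rho^{2d+6}E_P$. Apply Proposition \ref{P:deliver} in case (H), with $H=C(\rho^{-1}+n_P)$. All the new cells have size $\rho r_P$, and
\begin{equation}\label{heavy}
\sum m_{P''}\leq Ck^3m_P,\qquad\sum E_{P''}n_{P''}\leq\rho^{-C}E_P\leq\rho^{-C-2d-6}m_P.
\end{equation}

Suppose now that $m_P\leq\rho^{2d+6}E_P$. Apply Proposition \ref{P:deliver} in case (L), where $\Sigma$ is the union of $\partial P$ and of $n_P$ hyperplane sections, and $H=Cn_P$. We keep the cells of size $\rho r_P$. Every other cell $P'$ is wide and satisfies $m_{P'}\leq2m_P\leq\rho^{d+3}E_{P'}$. In $P'$ we apply Proposition \ref{P:stir}, which gives an integer $H_1\leq k^{Ck^2}$ and a set $\Sigma_1$.

Cut $P'$, together with the segments of its links, into $H_1$ equal time slabs. Each slab is a cell of speed $H_1a_{P'}$ and energy $H_1^2E_{P'}$, and its plan has mass at most $m_{P'}$. The stirred field is subordinate to it. Stretching time by the factor $H_1$ multiplies covering numbers by at most $H_1$. So in each slab the field is $CH_1^2$-sparse, with respect to the union of the boundary of the slab and the part of $\Sigma_1$ in it.

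Apply Proposition \ref{P:deliver}, case (L), once more in each slab. No wide cells appear this time, since the field is exact outside $\Sigma_1$. Thus all the cells obtained from $P$ have size at most $\rho r_P$, and
\begin{equation}\label{light}
\sum m_{P''}\leq k^{Ck^2}m_P,\qquad\sum E_{P''}n_{P''}\leq k^{Ck^2}E_Pn_P.
\end{equation}

In both cases $n_{P''}\leq\max\{n_P,k^{Ck^2}\rho^{-d}\}+C\leq\rho_{k+1}^{-d-1}$. The other inductive properties are contained in the two propositions.

\step{2}{Growth of the total energy}

Let $\mathcal M_k:=\sum_{\mathcal P_k}m_P$ and $\mathcal W_k:=\sum_{\mathcal P_k}E_Pn_P$. By \eqref{heavy} and \eqref{light},
$$\mathcal M_{k+1}\leq k^{Ck^2}\mathcal M_k,\qquad\mathcal W_{k+1}\leq k^{Ck^2}\mathcal W_k+2^{Ck^3}\mathcal M_k.$$
The first inequality does not involve $\mathcal W_k$. So the large factor $2^{Ck^3}$ appears at most once in each term of the solution of this recursion, and
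\begin{equation}\label{growth}
\mathcal M_k+\mathcal W_k\lesssim k^{Ck^3}.
\end{equation}
Let $a_k$ be the function which equals $a_P$ on each $P\in\mathcal P_k$. The volume of $P$ lies between $r_P^{d+1}/a_P$ and $3^dr_P^{d+1}/a_P$. Hence
\begin{equation}\label{speed}
\int_\Omega a_k^3\leq C\sum_PE_Pr_P\leq C\mathcal W_kr_k\longrightarrow0.
\end{equation}

\step{3}{Regularity of the velocity}

Fix $p\geq3$ such that $\kappa:=1-\frac d2(p-3)>0$. In particular $p<4$. The increment $w_k:=v_{k+1}-v_k$ is a sum of terms $w$, one for each stirred cell $P'$. These cells have disjoint interiors, sizes at most $r_k$, and total energy at most $Ck^6\mathcal W_k$.

In the frame of $P'$ we have $|w|\leq H_1$. By sparseness, the jump set of $w$ has $\mathcal H^d$ measure at most $CH_1$. So the total variation of $w$ is at most $CH_1^2$, and $\norm{\delta_hw}_{L^1}\leq CH_1^2\min\{1,|h|\}$. We return to the original variables, writing $r,a,E$ for the size, speed and energy of $P'$. Since $a^{p-3}=E^{\frac{p-3}2}r^{\kappa-1}$, we obtain
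$$\norm{\delta_hw}_{L^p_{x,t}}^p\leq CH_1^{p+1}a^{p-3}E\min\{r,|h|\}\leq CH_1^{p+1}E^{\frac{p-1}2}\min\{r,|h|\}^\kappa.$$
At almost every point, at most two of the terms $\delta_hw$ are non-zero. Summing and using \eqref{growth},
\begin{equation}\label{incr}
\norm{\delta_hw_k}^p_{L^p_{x,t}}\lesssim k^{Ck^3}\min\{r_k,|h|\}^\kappa,\qquad\text{and similarly}\qquad\norm{w_k}_{L^p_{x,t}}^p\lesssim k^{Ck^3}r_k^\kappa.
\end{equation}
Thus $v_k$ converges in $L^p_{x,t}$ to $u:=\sum_kw_k$.

Let $0<|h|\leq\frac12$. If $2^{-k^4/10}\leq|h|$, then $r_k\lesssim|h|2^{-k^4/10}$. These indices contribute at most a constant times $|h|^{\kappa/p}$ to $\norm{\delta_hu}_{L^p_{x,t}}$. The other indices satisfy $k\leq C|\log|h||^{1/4}$, so that $k^3\log k=o(|\log|h||^{4/5})$ as $h\to0$. We conclude that
\begin{equation}\label{final}
\norm{\delta_hu}^p_{L^p_{x,t}}\lesssim|h|^\kappa\exp\left(\big|\log|h|\big|^{\frac45}\right).
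\end{equation}
For $0<\sigma p<\kappa$, the right hand side is integrable near the origin against $|h|^{-d-\sigma p}\,dh$. By Fubini's theorem, $u\in L^p_tW^{\sigma,p}_x\subset L^p_tB^\sigma_{p,\infty}$.

\step{4}{The limit}

Since $Z_k$ is admissible and subordinate to each cell, $|R_k|\leq2a_k^2$ and $|J_k|\leq a_k^3$. By \eqref{speed}, $R_k\to0$ in $L^{3/2}_{x,t}$ and $J_k\to0$ in $L^1_{x,t}$. By \eqref{lin}, the compactly supported pressure $q_k$ solves
$$-\Delta q_k=\dv\dv(v_k\otimes v_k+R_k).$$
The Calder\'on--Zygmund estimate shows that $q_k$ converges in $L^{3/2}_{x,t}$ to some $q$ supported in $\Omega$. From \eqref{derived} we deduce
$$Z_k\longrightarrow\Big(u,\ u\otimes u+qI,\ \tfrac12|u|^2,\ \big(\tfrac12|u|^2+q\big)u\Big)\qquad\text{in }L^1_{x,t}.$$
Hence $(u,q)$ solves the Euler equations on $\R^{d+1}$, and $D[Z_k]$ converges to its Duchon--Robert distribution.

A link of $P\in\mathcal P_k$ has length at most $C\frac{r_P}{a_P}(1+|U_P|+a_P)$. Moreover $m_P\frac{r_P}{a_P}\leq E_P\frac{r_P}{a_P}\leq\int_Pa_k^2$, and $|U_P|\leq|v_k|+a_k$ on $P$. Thus, for any test function $\varphi$,
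$$\Big|\sum_{P\in\mathcal P_k}\langle\partial\pi_P,\varphi\rangle\Big|\leq C\norm{\nabla_{x,t}\varphi}_{L^\infty}\int_\Omega a_k^2\,(1+|v_k|+a_k)\longrightarrow0,$$
by \eqref{speed} and H\"older's inequality. By \eqref{induction}, $D=\tilde\mu$ on $\R^{d+1}$. Testing this identity with functions of time, and using that $u=0$ for $t>T$, we find that the kinetic energy at a.e.\ time $t$ equals $\tilde\mu(\R^d\times(t,\infty))$. This is (ii), and it implies $u\in L^\infty_tL^2_x$.

Finally, we sum the translates of $(u,q)$ by $\Z^d$. Their supports overlap in null sets, so the sum is a weak solution to \eqref{E} with $D=\mu$, and it satisfies \eqref{final} on $\T^d$. Subtracting the spatial mean from $q$ does not change \eqref{DR}, because $\dv u=0$.
\end{proof}

\section{Corollaries}\label{s:cor}

\subsection{Geometry of the dissipation}

\begin{proof}[Proof of Corollary \ref{C:dim}]
Given a non-empty compact set, apply Theorem \ref{T:main} to $\sum_j2^{-j}\delta_{z_j}$, where $\{z_j\}$ is dense in the set. For the second claim, apply it to the restriction of $\mathcal H^\gamma$ to a point if $\gamma=0$, to a cube if $\gamma=d+1$, and to a self-similar Cantor set of dimension $\gamma$ otherwise.
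\end{proof}

We can also characterize the possible pairs of kinetic energy and dissipation.

\begin{corollary}[The global balance is the only constraint]
Let $\mathcal E\in L^\infty(0,T)$ be non-negative, let $\mu$ be a non-negative Radon measure on $\T^d\times(0,T)$, and let $\sigma\in(0,\frac13)$. There is a weak solution $u\in L^3_tB^\sigma_{3,\infty}$ to \eqref{E} with kinetic energy $\mathcal E$ and $D=\mu$ if and only if $-\mathcal E'$ is the time marginal of $\mu$.
\end{corollary}

\begin{proof}
Necessity follows by testing \eqref{DR} with functions of time. Conversely, the condition forces $\mu$ to be finite, and it gives $\mathcal E(t)=E_0+\mu(\T^d\times(t,T))$ a.e., for some $E_0\geq0$. Theorem \ref{T:main} applies.
\end{proof}

\subsection{The third order exponent}
Set $S_3(\ell):=\sup_{|h|\leq\ell}\norm{\delta_hu}^3_{L^3_{x,t}}$.

\begin{corollary}[Exact Kolmogorov exponent]\label{C:zeta}
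If $\mu\neq0$, the solution in Theorem \ref{T:main} satisfies
$$\zeta_3:=\lim_{\ell\to0}\frac{\log S_3(\ell)}{\log\ell}=1.$$
\end{corollary}

\begin{proof}
By \cite{DR00}, $D$ is the distributional limit of $\frac14\int\nabla\phi_\ell(h)\cdot\delta_hu\,|\delta_hu|^2\,dh$, where $\phi_\ell$ is an even mollifier supported in $\{|h|\leq\ell\}$. The $L^1_{x,t}$ norm of this expression is at most $CS_3(\ell)/\ell$. Hence $\liminf_{\ell\to0}S_3(\ell)/\ell>0$. The matching upper bound is \eqref{S3}.
\end{proof}

\section{Discussion}\label{s:disc}

\subsection{Models of intermittent dissipation}
Since Kolmogorov's refined theory \cite{K62}, intermittency has often been modelled by postulating a random measure for the dissipation. Examples are Mandelbrot's cascades \cite{M74}, the $\beta$-model \cite{FSN78}, Gaussian multiplicative chaos \cite{Ka85} and the binomial measures fitted to data in \cite{MS91}. Theorem \ref{T:main} shows that every realization of such a model which is a finite measure in space-time is exactly the dissipation of an Euler flow. When the measure is non-zero, this flow has $\zeta_3=1$ by Corollary \ref{C:zeta}.

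So the Euler equations, the local energy inequality and the value $\zeta_3=1$ cannot by themselves select one of these models. On the other hand, if $\mu\neq0$ is concentrated on a set of dimension $\gamma<d+1$, then \eqref{rigid} forces our solutions to have a regularity exponent strictly below $\frac13$ for every $p>3$.

\subsection{Sharpness of the results}
The first argument below is a special case of the cutoff estimates of \cite{DDI24}.

\begin{proof}[Proof of Proposition \ref{P:sharp}]
For (i), let $u\in L^p_tB^\sigma_{p,\infty}$ be a weak solution. The assumptions give
$$\max\Big\{0,\frac dp-\sigma\Big\}<\frac d2-\frac{d+2}{2p}.$$
By Sobolev embedding, $u\in L^p_tL^s_x$ for some $s\in[p,\infty)$ such that $\varepsilon:=\frac d2-\frac{d+2}{2p}-\frac ds>0$. Consequently $q\in L^{p/2}_tL^{s/2}_x$. Let $\varphi_r$ be a standard cutoff which equals $1$ at a given point, with spatial radius $r$ and duration $r^{1+d/2}$. By \eqref{DR} and H\"older's inequality, $|\langle D,\varphi_r\rangle|\lesssim r^{2\varepsilon}+r^{3\varepsilon}$. Letting $r\to0$ shows that $D$ is not a Dirac mass.

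For (ii), let $g:=\mathrm{p.v.}\cot(\pi x_1)$ and $t_0\in(0,T)$. The distribution $g$ has zero mean and is not a measure. The product $g\otimes\delta_{t_0}$ is a bounded functional on $C^\varepsilon$ for every $\varepsilon>0$, so by duality it lies locally in $B^{-\varepsilon}_{1,\infty}$. Suppose that it is the Duchon--Robert distribution of some $u\in L^3_{x,t}$. Then the kinetic energy equals a constant $\mathcal E$. For $\psi\in C^\infty(\T^d)$, the function $t\mapsto\frac12\int\psi|u|^2\,dx$ is bounded by $\mathcal E\norm{\psi}_{L^\infty}$. By \eqref{DR}, its derivative is an integrable function minus $\langle g,\psi\rangle\delta_{t_0}$. Hence $|\langle g,\psi\rangle|\leq2\mathcal E\norm{\psi}_{L^\infty}$ for all $\psi$, a contradiction.
\end{proof}

\subsection{Comparison with earlier constructions}\label{S:comparison}
Non-conservative H\"older continuous solutions exist for all exponents below $\frac13$ by the work of Isett \cite{Is18}, with prescribed kinetic energy by \cite{BDSV19}, and in two dimensions by \cite{GR24}. Intermittent solutions were built in \cite{NV23}, and solutions with a small set of singular times in \cite{DH22}. In these works $D$ is not known to be a measure.

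The local energy inequality was first achieved for bounded solutions in \cite{DS10}. Gebhard and Kolumb\'an \cite{GK22} prescribe continuous dissipation densities for bounded solutions in two dimensions. H\"older continuous solutions with $D\geq0$ were obtained by Isett \cite{Is22} and, for exponents below $\frac17$, by De Lellis and Kwon \cite{DK22}. The full range $\sigma<\frac13$ in the $L^3$ scale is due to \cite{GKN}. As recorded in \cite{DDII}, the constructions with fractional regularity do not yield a lower-dimensional dissipation measure. Loss of energy at a single instant is known for merely bounded solutions \cite{DS10}, and in the presence of an external force \cite{BD23}. In the opposite direction, \cite{DIN26} excludes dissipation on rectifiable hypersurfaces when velocity and pressure are bounded and have traces. Theorem \ref{T:main} shows that Besov regularity below $\frac13$ cannot replace those assumptions.

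Several ingredients of our proof come from earlier work. The use of plane waves for a relaxed Euler system is due to De Lellis and Sz\'ekelyhidi \cite{DS09}. The system with the energy and its flux as additional unknowns was studied in \cite{GK22}. The energy current, and its cancellation by a cubic moment, go back to \cite{Is22}. Dominating the errors by a localized isotropic stress is related to the intermittent pressure of \cite{GKN}. Iterated laminates are classical \cite{MS03}, and R\"uland, Zillinger and Zwicknagl \cite{RZZ18} derived fractional regularity for piecewise affine constructions in elasticity by balancing volume against perimeter. The plans and the merging of routes into tubes are inspired by branched transport \cite{Xia03}.

\subsection{What remains open}
We do not know whether the subpolynomial factor in \eqref{S3} can be removed for every $\mu$. Our solutions are not claimed to be bounded or continuous in time, and for atomic $\mu$ they cannot be bounded. In these respects Theorem \ref{T:main} does not contain the result of \cite{GKN}, whose solutions are continuous in time and have high integrability. For $p>3$ we obtain the regularity which is optimal for the worst measure, not the one which is optimal for a given measure. Finally, the initial datum is not prescribed, and we do not claim that our solutions arise as inviscid limits of the Navier--Stokes equations.

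\end{document}
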